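\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CAT}{{\rm CAT}}
\newcommand{\lk}{{\rm lk}}
\newcommand{\rank}{{\rm rank}}
\newcommand{\id}{{\rm id}}
\newcommand{\Dbl}{{\mathcal D}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\sss}{\smallsetminus}

\title{Nonpositively curved links in every closed manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed smooth or PL manifold $M$, of any dimension $n\geq 2$, contains an embedded closed submanifold $L$ of codimension two whose exterior is locally $\CAT(0)$ with totally geodesic boundary. For every $k\geq 2$, there is a $k$--fold cyclic cover of $M$ branched over $L$ which is also locally $\CAT(0)$. In particular, every such smooth manifold is the quotient of a closed aspherical manifold by a smooth involution. The submanifold can be chosen to be filling in the sense of Freedman--Krushkal.
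\end{abstract}

\maketitle

\section{Introduction}

A \emph{link} in a closed $n$--manifold $M$ is a closed embedded submanifold $L$ of codimension two with a product neighborhood $L\times D^2$. Its \emph{exterior}, $E_L$, is the complement of the interior of this neighborhood. In dimension three, links tie arbitrary manifolds to geometry. By work of Myers \cite{Myers} and Thurston \cite{Thurston}, every closed orientable $3$--manifold contains a hyperbolic knot, and so is a Dehn filling of an aspherical manifold with incompressible boundary. Leininger and Wu recently gave an explicit construction of such links, by placing one fixed tangle in each tetrahedron of a triangulation. They used it to answer a question of Freedman and Krushkal \cite{FK} about \emph{filling} links, whose definition we recall below.

\begin{theorem}[\cite{LW1,LW2}]\label{thm:LW}
Every closed orientable $3$--manifold contains a filling link whose complement has a complete, locally $\CAT(-1)$ metric. It also contains a filling knot.
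\end{theorem}

Much less is known about the geometry of links in higher dimensions. Ivan\v si\'c found five tori in $S^4$ with hyperbolic complement \cite{Ivansic}, and there are further examples in particular $4$--manifolds \cite{IRT,Saratchandran,Martelli}. Constant curvature is too much to ask for in general: a $4$--manifold containing a link with finite-volume hyperbolic complement has positive Euler characteristic. Even asphericity is restrictive. For example, when $n\geq4$, a knotted $(n-2)$--sphere in $S^n$ has aspherical complement only if its group is infinite cyclic \cite{Eckmann}. In a different direction, hyperbolization \cite{Gromov,DJ,CD} produces a nonpositively curved manifold mapping onto any given triangulated one. It does so by changing the topology of every simplex, not by deleting or branching over a submanifold.

Our main result is that nonpositively curved links exist in all manifolds of all dimensions. Throughout, \emph{nonpositively curved} means locally $\CAT(0)$, and $M$ is connected but need not be orientable.

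\begin{theorem}\label{thm:main}
Let $M$ be a closed PL manifold of dimension $n\geq2$. There is a link $L\subset M$ with the following properties.
\begin{enumerate}
\item The exterior $E_L$ is a nonpositively curved cube complex, and its boundary is totally geodesic and isometric to a product $L\times S^1$. In particular, $E_L$ and all components of $L$ are aspherical, and every component of $\partial E_L$ is $\pi_1$--injective.
\item For every $k\geq2$, there is a $k$--fold cyclic cover $M_k\to M$, branched over $L$, such that $M_k$ is a nonpositively curved cube complex on which the deck group acts by isometries.
\end{enumerate}
If $M$ is smooth, then $L$ can be chosen to be a smooth submanifold.
\end{theorem}

To our knowledge, even the asphericity statements are new for a general $4$--manifold, and for spheres of large dimension. The case $k=2$ gives the following.

\begin{corollary}\label{cor:quotient}
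Let $n\geq 2$. Every closed smooth $n$--manifold is the orbit space of a smooth involution of a closed aspherical manifold, with fixed set of codimension two. Every closed PL $n$--manifold is the quotient of $\mathbb R^n$, with a $\CAT(0)$ metric, by a discrete group of isometries whose point stabilizers have order at most two.
\end{corollary}

Gromov has asked whether every closed smooth $n$--manifold is a quotient of $\mathbb H^n$ by a discrete group of isometries; see \cite{Gromov2,PP}, and \cite{HLMW} for orientable $3$--manifolds. The corollary settles the analogous question for $\CAT(0)$ metrics, with the simplest possible singular set. It can also be viewed as a manifold version of Leary's theorem that every simplicial complex is homotopy equivalent to the quotient of a nonpositively curved cube complex by an involution \cite{Leary}.

The notion of a filling link makes sense in any dimension. Following \cite{LW1}, call $L\subset M$ \emph{full rank--$m$ filling} if the following holds for every finite connected graph $\Gamma$ with $\rank(\pi_1\Gamma)\leq m$ and every map $f\colon\Gamma\to M\sss L$: if the image of $\pi_1\Gamma$ in $\pi_1M$ has the same rank as $\pi_1\Gamma$, then $f_*\colon\pi_1\Gamma\to\pi_1(M\sss L)$ is injective. For $m=\rank(\pi_1M)$, this implies that $L$ is filling in the sense of \cite{FK}. Our links have this property as well.

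\begin{theorem}\label{thm:filling}
For every $m\geq1$, the link in Theorem~\ref{thm:main} can be chosen to be full rank--$m$ filling.
\end{theorem}

As in \cite{LW1}, we obtain $L$ by placing one fixed tangle in each simplex of a triangulation, and the work is in finding the tangle. The obstacle, which is absent in dimension three, is that submanifolds of codimension two cross. It is not hard to make a simplex nonpositively curved by deleting sheets that are allowed to intersect. However, the usual way of removing an intersection, replacing $\{zw=0\}$ by $\{zw=\epsilon\}$, makes the local fundamental group cyclic, and so destroys the incompressibility on which such constructions depend.

The heart of this paper is a way of removing intersections that preserves nonpositive curvature. We replace each of two crossing sheets by four parallel copies. We then replace a neighborhood of the crossing by the product of the double locus with a fixed $4$--dimensional piece, which we call the \emph{connector}. One connector suffices for all dimensions.

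\begin{remark}
Our links are not connected in general, and our metrics contain flat tori. We do not know whether, for $n\geq4$, one can always take $L$ to be connected, or $\pi_1M_k$ to be Gromov hyperbolic.
\end{remark}

The paper is organized as follows. Section~\ref{sec:prelims} introduces the cubed manifolds with corners that we work with, and states the results we quote. In Section~\ref{sec:construction} we build an auxiliary tangle in the $4$--ball, then the connector, then a tangle in the $n$--simplex, and finally the links. Theorem~\ref{thm:main} and Corollary~\ref{cor:quotient} are proved in Section~\ref{sec:npc}, and Theorem~\ref{thm:filling} in Section~\ref{sec:filling}.

\section{Preliminaries}\label{sec:prelims}

Balls, spheres and homeomorphisms are PL unless we say otherwise. We use $*$ for the join of simplicial complexes, and regard the empty set as both a simplex and a sphere of dimension $-1$.

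\subsection{Tiles}
A finite cube complex is nonpositively curved if and only if all of its vertex links are flag simplicial complexes. It is then aspherical. A subcomplex whose vertex links are full subcomplexes is locally convex, or \emph{totally geodesic}, and its components are $\pi_1$--injective. See \cite[Chapters II.4 and II.5]{BH}.

\begin{defn}
An \emph{$n$--tile} is a finite cube complex $X$, possibly disconnected or empty, such that the link of each vertex $v$ is a join
\[ \lk_X(v)=\sigma_v*S_v, \]
where, for some $0\leq j\leq n$, $\sigma_v$ is a $(j-1)$--simplex and $S_v$ is a flag PL sphere of dimension $n-j-1$. A \emph{side} of $X$ is a subcomplex $G$ such that, for every vertex $v\in G$, $\lk_G(v)$ is obtained from $\lk_X(v)$ by deleting one vertex of $\sigma_v$.
\end{defn}

A tile is a nonpositively curved manifold with right-angled corners: near $v$, it is the product of $[0,\infty)^j$ with the cone on $S_v$. A side is a totally geodesic $(n-1)$--tile in $\partial X$, and has a product collar. When we list \emph{the sides} of $X$, we mean sides that cover $\partial X$, no two of which share a component. Any two of them intersect in a side of each.

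\begin{lemma}\label{lem:tiles}
The following operations produce tiles.
\begin{enumerate}
\item If $X$ and $X'$ are tiles, so is $X\times X'$. Its sides are the products $G\times X'$ and $X\times G'$, where $G$ and $G'$ run over the sides of $X$ and $X'$.
\item If tiles $X$ and $X'$ are glued by a cubical isomorphism between sides $G\subset X$ and $G'\subset X'$, the result is a tile. If $H\subset X$ and $H'\subset X'$ are other sides, possibly empty, and the gluing takes $H\cap G$ to $H'\cap G'$, then $H\cup H'$ is a side of the result.
\item If the nerve of the facets of a simple polytope is flag, then the standard cubical subdivision of the polytope is a tile, and the facets are its sides.
\end{enumerate}
\end{lemma}

\begin{proof}
Links in a product are joins, and a join of flag spheres is a flag sphere. This proves (1). In (2), the link of a vertex $v\in G$ in the glued complex is $S^0*\lk_G(v)$, and both claims follow. In (3), the subdivision has a vertex for each face of the polytope. For a face of codimension $j$, the link of this vertex is the join of a $(j-1)$--simplex with the link of the corresponding simplex of the nerve.
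\end{proof}

Let $C$ be the circle with four edges, identified with $\partial D^2$.

\begin{defn}
A \emph{tube} of a tile $X$ is a side $T$ together with a cubical isomorphism $T\cong\Sigma\times C$, for some tile $\Sigma$. Each other side $G$ meets $T$ in $\Sigma_G\times C$, for a side $\Sigma_G$ of $\Sigma$. To \emph{cap off} the tube is to form
\[ \bar X=X\cup(\Sigma\times D^2),\qquad \bar G=G\cup(\Sigma_G\times D^2). \]
\end{defn}

Thus $\bar X$ is a manifold with corners whose sides are the $\bar G$, and $X$ is the exterior of the properly embedded \emph{tangle} $\Sigma\times\{0\}\subset\bar X$. Suppose two tiles with tubes are glued along other sides, by a map that has the form $h\times\id_C$ where these sides meet the tubes. Then the two tubes join up to form a tube, and capping off commutes with the gluing. Whenever we join tubes below, the gluing has this form.

\subsection{Balls and smoothings}
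Recall that a homeomorphism between the boundaries of two balls extends to the balls, by coning. Also, the union of two $d$--balls along a $(d-1)$--ball in their boundaries is a ball \cite[Chapter 3]{RS}.

Given subsets $H_1,\ldots,H_r$ of a space $X$, write $H_I=\bigcap_{i\in I}H_i$, with $H_\varnothing=X$. Let
\[ \Dbl(X;H_1,\ldots,H_r)=\big(X\times(\mathbb Z/2)^r\big)/\!\sim, \]
where $(x,g)\sim(x,g+e_i)$ for $x\in H_i$, and $e_1,\ldots,e_r$ is the standard basis. This space is obtained from $X$ by doubling $r$ times, along the preimages of the $H_i$, in any order. If $X'\subset X$, we write $\Dbl(X';H_1,\ldots,H_r)$ for the part lying over $X'$.

\begin{lemma}\label{lem:balls}
Let $X$ be a $d$--ball with subpolyhedra $H_1,\ldots,H_r$.
\begin{enumerate}
\item Suppose each $H_I$ is a ball of dimension $d-|I|\geq 0$, and $H_{I\cup\{i\}}\subset\partial H_I$ for $i\notin I$. Then $\Dbl(X;H_1,\ldots,H_r)$ is a ball.
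\item Suppose $r=d+1$, that $H_{\{1,\ldots,r\}}$ is empty, and that every other $H_I$ is a ball of dimension $d-|I|$ with boundary $\bigcup_{i\notin I}H_{I\cup\{i\}}$. Then there is a homeomorphism from $X$ to a simplex taking the $H_i$ to the facets.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), double along $H_r$. For $r\notin I$, the preimage of $H_I$ is the double of $H_I$ along $H_{I\cup\{r\}}$, which is a ball. For $i\notin I\cup\{r\}$, the balls $H_{I\cup\{i\}}$ and $H_{I\cup\{r\}}$ in $\partial H_I$ have disjoint interiors, so the preimage of $H_{I\cup\{i\}}$ lies in the boundary of the preimage of $H_I$. Now induct on $r$. For (2), define the homeomorphism on the $H_I$ in order of increasing dimension, by coning.
\end{proof}

To pass to the smooth category we use the following standard consequence of the Cairns--Hirsch product theorem, and of the fact that concordant smoothings are isotopic.

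\begin{theorem}[{see \cite[Part I]{HM}}]\label{thm:smoothing}
Let $M$ be a closed smooth manifold with its Whitehead PL structure, and let $L\subset M$ be a closed PL submanifold with a PL neighborhood $L\times D^2$. Then some topological homeomorphism of $M$ takes $L$ to a smooth submanifold, and a smaller product neighborhood of $L$ to a smooth product neighborhood.
\end{theorem}

\subsection{Theorems of Hagen and Kapovich--Weidmann}
These results are needed only in Section~\ref{sec:filling}. Let $\W$ be a nonempty set of hyperplanes in a $\CAT(0)$ cube complex. Let $\mathcal G(\W)$ be the graph with vertex set $\W$, in which two distinct hyperplanes are adjacent if no member of $\W$ separates them. This is the contact graph of the $\CAT(0)$ cube complex dual to $\W$, the restriction quotient of \cite{CS}. Hagen proved that contact graphs are quasi-isometric to trees, with universal constants. In particular, we have the following.

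\begin{theorem}[\cite{Hagen}]\label{thm:hagen}
There is a universal $\delta_0>0$ such that $\mathcal G(\W)$ is always connected and $\delta_0$--hyperbolic.
\end{theorem}

We state the theorem of Kapovich and Weidmann in the form used in \cite{LW2}.

\begin{theorem}[\cite{KW}]\label{thm:KW}
For every $j\geq1$ there is a constant $c(j)$ for which the following holds. If a group generated by $g_1,\ldots,g_j$ acts isometrically on a $\delta$--hyperbolic geodesic space, $\delta>0$, then either the group is free on $g_1,\ldots,g_j$, or this tuple is Nielsen equivalent to one whose first entry moves some point a distance less than $\delta\,c(j)$.
\end{theorem}

\section{Constructions of links}\label{sec:construction}

\subsection{An auxiliary tangle}\label{sub:aux}
We begin with a tangle in the $4$--ball. It is modeled on one half of Ivan\v si\'c's link, as described by Martelli \cite{Martelli}, who showed that the double branched cover of that link has geometry $\mathbb H^2\times\mathbb H^2$. Merging facets of a polytope to obtain branched covers of spheres also appears in work of Erokhovets \cite{Erokhovets}. We will verify directly everything that we use.

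Let $\Pi_a$ and $\Pi_b$ be pentagons with edges labeled by $\mathbb Z/5$. The labels occur in the cyclic order $0,1,2,3,4$ in $\Pi_a$, and in the cyclic order $0,2,4,1,3$ in $\Pi_b$. The simple polytope $\Pi=\Pi_a\times\Pi_b$ has ten facets,
\[ a_i=(\text{edge }i)\times\Pi_b\qquad\text{and}\qquad b_i=\Pi_a\times(\text{edge }i). \]
Every $a_i$ meets every $b_j$. For $i\neq j$, the facets $a_i$ and $a_j$ meet exactly when $i-j=\pm1$, and $b_i$ and $b_j$ meet exactly when $i-j=\pm2$. Consequently, the five squares
\[ s_i=a_i\cap b_i \]
are pairwise disjoint. The rule $a_i\mapsto b_{2i}$, $b_i\mapsto a_{2i}$ defines a combinatorial symmetry of $\Pi$ which exchanges the two factors. Set $H_i=a_i\cup b_i$.

Let $\Lambda\subset\Pi$ be the simple polytope obtained by truncating $s_1,s_2,s_3,s_4$, but not $s_0$. Each truncation removes the product of $s_i$ with a triangle, and creates a facet $c_i\cong s_i\times[0,2]$. The nerve of $\Pi$ is the join of two $5$--cycles, and the nerve of $\Lambda$ is obtained from it by four stellar subdivisions of edges. Subdividing an edge of a flag complex gives a flag complex, so $\Lambda$ is a tile. For $1\leq i\leq4$, the set $H_i\cap\Lambda$ consists of two disjoint facets, and so is a side. By Lemma~\ref{lem:tiles},
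\[ B_0=\Dbl(\Lambda;H_1,H_2,H_3,H_4) \]
is a $4$--tile.

The side $H_i\cap\Lambda$ meets $c_i$ in $s_i\times\{0,2\}$, and each other $H_j$ meets $c_i$ in the product of an edge of $s_i$ with $[0,2]$. Doubling along $H_i$ turns the factor $[0,2]$ into $C$, so the preimage of $c_1\sqcup\cdots\sqcup c_4$ is a tube of $B_0$. The same doubling turns the removed triangle into a disk bounded by $C$. Hence
\[ \bar B_0=\Dbl(\Pi;H_1,H_2,H_3,H_4). \]

The remaining sides of $B_0$ are the preimages $Q_a$ and $Q_b$ of $a_0$ and $b_0$. Write $s_0=e_a\times e_b$, where $e_a\subset\Pi_a$ and $e_b\subset\Pi_b$ are the edges labeled $0$. In the cubical subdivision, each of these is a copy of $[0,2]$. The endpoints of $e_a$ correspond to $H_1$ and $H_4$, and those of $e_b$ to $H_2$ and $H_3$. Therefore
\[ Q_a\cap Q_b=C_a\times C_b, \]
where $C_a$ and $C_b$ are circles with eight edges, made of four copies of $e_a$ and $e_b$, respectively. They come with folding maps $C_a\to e_a$ and $C_b\to e_b$. Let $D_a$ and $D_b$ be disks bounded by $C_a$ and $C_b$.

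Finally, consider the $3$--tiles
\[ N_a=\Dbl(a_0\cap\Lambda;H_1,H_4)\qquad\text{and}\qquad N_b=\Dbl(b_0\cap\Lambda;H_2,H_3). \]
The facet $a_0$ misses $a_2$ and $a_3$, and hence $c_2$ and $c_3$. So the sides of $N_a$ are a tube coming from $c_1$ and $c_4$, the annulus $C_a\times e_b$, and two disjoint \emph{ends} coming from $b_2$ and $b_3$. Each end meets the tube in two circles. The side $Q_a$ consists of four copies of $N_a$, glued in a cycle along their ends. The symmetric statements hold for $N_b$. It may help to picture $N_a$ as the exterior of a clasp, and $Q_a$ as the exterior of a chain of four circles in a solid torus.

\begin{proposition}\label{prop:aux}
The manifold $\bar B_0$ is a $4$--ball. The identity maps of the annuli $C_a\times e_b$ and $e_a\times C_b$ extend to homeomorphisms
\[ \bar N_a\cong D_a\times e_b\qquad\text{and}\qquad \bar N_b\cong e_a\times D_b. \]
\end{proposition}

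\begin{proof}
For $1\leq i\leq4$, near $s_i$ the pair $(\Pi,H_i)$ is the product of $s_i$ with a half-disk and its diameter, and the other facets respect this product. Thus $\Pi$ is a PL manifold with corners whose sides are $H_1,\ldots,H_4,a_0,b_0$. To apply Lemma~\ref{lem:balls}(1), it remains to check that $H_I$ is a ball for each $I\subset\{1,2,3,4\}$.

We write intersections of facets by juxtaposition. The set $H_I$ is the union of the faces obtained by choosing one of $a_i$ or $b_i$ for each $i\in I$. Up to the symmetry of $\Pi$ described above, the nonempty ones are as follows.
\[
\begin{array}{l|l}
I & \text{faces whose union is } H_I\\ \hline
\{i\} & a_i,\quad b_i\\
\{i,i+1\} & a_ib_{i+1},\quad a_ia_{i+1},\quad b_ia_{i+1}\\
\{i-1,i,i+1\} & a_{i-1}a_ib_{i+1},\quad b_{i-1}a_ib_{i+1},\quad b_{i-1}a_ia_{i+1}\\
\{1,2,3,4\} & b_1a_2a_3b_4
\end{array}
\]
In each row, the faces have dimension $4-|I|$, consecutive ones meet in a common face of codimension one, and non-consecutive ones are disjoint. So every $H_I$ is a ball, and hence so is $\bar B_0$.

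Similarly, $a_0\cap H_1$ is the union of the polygons $a_0a_1$ and $a_0b_1$ along an edge, and likewise for $a_0\cap H_4$. The set $a_0\cap H_1\cap H_4$ is the arc formed by the edges $a_0a_1b_4$, $a_0b_1b_4$ and $a_0b_1a_4$. Thus $\bar N_a=\Dbl(a_0;H_1,H_4)$ is a $3$--ball. Its boundary is the union of the annulus $C_a\times e_b$ with the two capped ends, which are therefore disks. Extend the identity of the annulus over these disks, and then over the ball. The argument for $\bar N_b$ is symmetric.
\end{proof}

We fix these homeomorphisms. Then $\bar Q_a=D_a\times C_b$, and $Q_a$ is the preimage of $N_a$ under the folding map $D_a\times C_b\to D_a\times e_b$. Symmetrically, $\bar Q_b=C_a\times D_b$.

\subsection{The connector}\label{sub:connector}
Two transverse families of parallel sheets meet the boundary of $D^2\times D^2$ in parallel copies of the cores of the two solid tori. The tangle in $\bar B_0$ meets the boundary in two chains instead. We now interpolate between these two patterns.

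\begin{proposition}\label{prop:connector}
There are $2$--tiles $R_a,R_b$ and a $4$--tile $B$, each with a tube, with the following properties.
\begin{enumerate}
\item Apart from its tube, each of $R_a$ and $R_b$ has one side, which is a copy of $C$. Both $\bar R_a$ and $\bar R_b$ are disks.
\item Apart from its tube, $B$ has two sides, $R_a\times C$ and $C\times R_b$, which meet in $C\times C$. The tube of $B$ restricts on these sides to the tubes coming from $R_a$ and $R_b$.
\item The identity of $(\bar R_a\times C)\cup(C\times\bar R_b)$ extends to a homeomorphism $\bar B\cong\bar R_a\times\bar R_b$.
\end{enumerate}
\end{proposition}

We call $B$ the \emph{connector}. It should be compared with $R_a\times R_b$, which has the same two outer sides, but has two tubes that cross.

\begin{proof}
We first construct a pair of pants. Slit the annulus $[0,4]\times(\mathbb R/8\mathbb Z)$, tiled by unit squares, along the segment $[1,3]\times\{0\}$. The slit opens into a circle with four edges. Glue a cylinder $C\times[0,2]$ to this circle along $C\times\{0\}$, and call the result $U$. The two ends of the slit lie in six squares each, all other interior vertices lie in four, and boundary vertices lie in two. So $U$ is a $2$--tile. It is a pair of pants, with an \emph{outer} circle $C=C\times\{2\}$ and two \emph{inner} circles with eight edges.

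Define $f\colon U\to[0,2]$ by $f(t,s)={\rm dist}(s,4\mathbb Z)$ on the annulus, and by the second coordinate on the cylinder. The surface $U$ is divided, edge to edge, into $1\times2$ rectangles, on each of which $f$ is the projection to the long side. We identify each inner circle with $C_a$ or $C_b$, as needed, in such a way that $f$ restricts to the folding map onto $e_a$ or $e_b$. Set
\begin{align*}
V_a&=(\id\times f)^{-1}(N_a)\subset D_a\times U,\\
V_b&=(f\times\id)^{-1}(N_b)\subset U\times D_b.
\end{align*}

We claim that these are tiles. The part of $V_a$ over a rectangle is a copy of $N_a\times[0,1]$, and we give it the product cubulation. Two such copies are glued by the identity of $N_a$ over a common long side, and along the product of an end of $N_a$ with $[0,1]$ over a common short side. Consider a vertex of $V_a$ which maps to the vertex $y\in N_a$. If $y$ is not on an end, its link is the join of $\lk_{N_a}(y)$ with one or two points. If $y$ is on an end $P$, the vertex lies over a corner $u$ of a rectangle, and its link is $\lk_P(y)*\lk_U(u)$. In both cases the link has the required form. The same applies to $V_b$.

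Let $P_a$ and $P_b$ be the ends of $N_a$ and $N_b$ corresponding to $2\in[0,2]$. The preimage of the tube of $N_a$ is a tube of $V_a$, and $\bar V_a=D_a\times U$. The other sides of $V_a$ are $C_a\times U$, a copy of $P_a\times C$ over the outer circle, and a copy of $Q_a$ over each inner circle. Symmetrically, $\bar V_b=U\times D_b$, and the other sides of $V_b$ are $U\times C_b$, $C\times P_b$, and two copies of $Q_b$.

Let $R_a$ be $U$ with a copy of $P_a$ attached along $C_a$ to each inner circle, and define $R_b$ in the same way. These are four-holed disks, and they satisfy (1).

We assemble $B$ in two layers. In $U\times U$, identify the inner circles of the first factor with $C_a$, and those of the second with $C_b$.
\begin{itemize}
\item Let $B'$ be obtained from $U\times U$ by attaching a copy of $V_b$ to each of its two sides $U\times C_b$. Apart from its tube, the sides of $B'$ are $C\times R_b$, $U\times C$, and two copies of
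\[ O=(C_a\times U)\cup Q_b\cup Q_b. \]
\item Let $B''$ be obtained from $V_a$ by attaching a copy of $B_0$ to each of its two sides $Q_a$. Apart from its tube, the sides of $B''$ are $P_a\times C$ and one copy of the same tile $O$.
\end{itemize}
Now attach a copy of $B''$ to each side $O$ of $B'$, by the identity, and call the result $B$. It is a tile by Lemma~\ref{lem:tiles}. Every gluing that meets a tube is the identity of $Q_a$ or $Q_b$ there, so the tubes join up to form a tube. The side $U\times C$ and the two copies of $P_a\times C$ join to form $R_a\times C$. This proves (2).

The disk $\bar R_a$ is $U$ with two copies of $D_a$ attached, and similarly for $\bar R_b$. So $\bar R_a\times\bar R_b$ is the union of $U\times U$, two copies of $D_a\times U=\bar V_a$, two copies of $U\times D_b=\bar V_b$, and four copies of $D_a\times D_b$. The manifold $\bar B$ is obtained by replacing each of the last four by a copy of $\bar B_0$, which has the same boundary $\bar Q_a\cup\bar Q_b$. Since $\bar B_0$ is a ball by Proposition~\ref{prop:aux}, (3) follows by coning.
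\end{proof}

\subsection{A tangle in the simplex}

\begin{proposition}\label{prop:simplex}
For every $n\geq1$, there is an $n$--tile $X_n$ whose sides are a tube and $n+1$ other sides $G_0,\ldots,G_n$, together with a homeomorphism $\bar X_n\cong\Delta^n$ taking $\bar G_i$ to the facet opposite the $i^{th}$ vertex. For $n\geq2$, the tube is nonempty.
\end{proposition}

\begin{proof}
We will need a right-angled triangle with a hole. Slit the cylinder $C\times[0,2]$ along $\{v\}\times[1,2]$ for three of the four vertices $v\in C$. Insert a square in each slit, gluing two of its adjacent edges to the two lips. Every interior vertex of the resulting surface $A$ lies in four or five squares, and $A$ is a $2$--tile. Its sides are the tube $C=C\times\{0\}$ and three arcs $\alpha_0,\alpha_1,\alpha_2$, and $\bar A$ is a triangle with these arcs as its sides. Let $p_1=\alpha_0\cap\alpha_1$ and $p_2=\alpha_0\cap\alpha_2$.

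Take $X_1=[0,1]$, with empty tube. Suppose $n\geq 2$ and that $X=X_{n-1}$ has been constructed, with tube $\Sigma\times C$ and other sides $G_0,\ldots,G_{n-1}$. Write $G=G_{n-1}$, and let $Z\times C$ be its intersection with the tube.

\medskip
\noindent\emph{Step 1: two tubes that cross.} Let
\[ Y=(X\times\alpha_0)\cup(G\times A), \]
glued along $G\times\alpha_0$. This is an $n$--tile. Its sides are
\begin{align*}
Y_i&=(G_i\times\alpha_0)\cup\big((G_i\cap G)\times A\big)\qquad(0\leq i\leq n-2),\\
Y_{n-1}&=(X\times p_1)\cup(G\times\alpha_1),\\
Y_n&=(X\times p_2)\cup(G\times\alpha_2),
\end{align*}
together with two tubes,
\[ T_a=\Sigma'\times C\qquad\text{and}\qquad T_b=G\times C, \]
where $\Sigma'=(\Sigma\times\alpha_0)\cup(Z\times A)$. The tubes intersect in $Z\times C\times C$. Here the first circle comes from the tube of $X$, and the second from the tube of $A$.

\medskip
\noindent\emph{Step 2: removing the crossing.} Form the tiles
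\begin{align*}
Y'&=Y\cup(\Sigma'\times R_a), &&\text{glued along } \Sigma'\times C,\\
Y''&=(G\times R_b)\cup(Z\times B), &&\text{glued along } Z\times C\times R_b.
\end{align*}
By Lemma~\ref{lem:tiles} and Proposition~\ref{prop:connector}(2), each of them has a side
\[ (G\times C)\cup(Z\times R_a\times C). \]
Let $X_n$ be the tile obtained by gluing $Y'$ to $Y''$ along this side.

Write the tubes of $R_a$, $R_b$ and $B$ as $F_a\times C$, $F_b\times C$ and $F\times C$. Thus $F_a$ and $F_b$ consist of four points each, and $F$ is a surface with boundary $(F_a\times C)\sqcup(C\times F_b)$. The tubes of the three pieces that we have attached to $Y$ join up to form a single nonempty tube of $X_n$, namely
\[ \big((\Sigma'\times F_a)\cup(Z\times F)\cup(G\times F_b)\big)\times C. \]
There are $n+1$ remaining sides. The $i^{th}$ is the union of $Y_i$ with the products of $R_a$, $B$ and $R_b$ with the sides of $\Sigma'$, $Z$ and $G$, respectively, that are cut out by $Y_i$.

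\medskip
\noindent\emph{Step 3: capping off.} By Proposition~\ref{prop:connector}(1) and (3),
\begin{align*}
\bar X_n&\cong Y\cup(\Sigma'\times D^2)\cup(G\times D^2)\cup(Z\times D^2\times D^2)\\
&=(\bar X\times\alpha_0)\cup(\bar G\times\bar A).
\end{align*}
The homeomorphism is the identity on $Y$ and on the factors $\Sigma'$, $G$ and $Z$. So it takes the capped sides to the sets given by the formulas for the $Y_i$, with $X$, $G_i$, $G$ and $A$ capped off.

For $I\subset\{0,\ldots,n-2\}$, let $\Phi=\bigcap_{i\in I}\bar G_i$ and $\Phi'=\Phi\cap\bar G$. By induction, $\Phi$ is a simplex of dimension $n-1-|I|$, and $\Phi'$ is one of its facets, empty exactly when $|I|=n-1$. The intersection of the capped sides indexed by $I$ with none, one, or both of the last two capped sides is, respectively,
\[ (\Phi\times\alpha_0)\cup(\Phi'\times\bar A),\qquad(\Phi\times p_j)\cup(\Phi'\times\alpha_j),\qquad\Phi'\times(\alpha_1\cap\alpha_2). \]
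Each of these is a ball of the expected dimension, except for the intersection of all $n+1$ sides, which is empty. Since $\bar X_n$ is a manifold with corners, the boundary of each ball is the union of its intersections with the other sides. Lemma~\ref{lem:balls}(2) completes the induction.
\end{proof}

\subsection{Constructing links and the theorems revisited}
Let $M$ be a closed PL $n$--manifold, $n\geq2$, and let $\tau$ be the barycentric subdivision of a PL triangulation of $M$. Then $\tau$ is flag. Color each vertex by the dimension of the simplex of which it is the barycenter. This defines a simplicial map
\[ \pi\colon M\to\Delta^n\cong\bar X_n=X_n\cup(\Sigma\times D^2), \]
which is a homeomorphism on each $n$--simplex. As in the hyperbolization procedures of \cite{Gromov,DJ}, we pull back our model by $\pi$. Set
\[ E(\tau)=\pi^{-1}(X_n)\qquad\text{and}\qquad K(\tau)=\pi^{-1}(\Sigma\times\{0\}). \]
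The set of facets of $\Delta^n$ containing a point $(y,z)\in\Sigma\times D^2$ depends only on $y$. Therefore
\begin{equation}\label{eq:decomposition}
M=E(\tau)\cup\big(K(\tau)\times D^2\big),\qquad\text{glued along }K(\tau)\times C.
\end{equation}
Fix a point $z_0\neq0$ in the interior of $D^2$, and define
\[ L(\tau)=K(\tau)\times\{0,z_0\}. \]
Theorems~\ref{thm:main} and \ref{thm:filling} follow from the next two statements, together with Theorem~\ref{thm:smoothing} in the smooth case.

\begin{theorem}\label{thm:main specific}
For every $\tau$ as above, $L(\tau)$ is a link satisfying (1) and (2) of Theorem~\ref{thm:main}.
\end{theorem}

\begin{theorem}\label{thm:filling specific}
Fix a metric on $M$ and $m\geq1$. If the simplices of $\tau$ have sufficiently small diameter, then $L(\tau)$ is full rank--$m$ filling.
\end{theorem}

\section{Nonpositively curved links and branched covers}\label{sec:npc}

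Write $E=E(\tau)$, $K=K(\tau)$ and $L=L(\tau)$. The space $E$ is a union of copies of $X_n$, one for each $n$--simplex of $\tau$, and so it is a cube complex.

\begin{lemma}\label{lem:E tile}
The complex $K$ is an $(n-2)$--tile without boundary, and $E$ is an $n$--tile whose only side is the tube $K\times C$.
\end{lemma}

\begin{proof}
Let $x$ be a vertex of $E$, let $v=\pi(x)$, and let $I=\{i\mid v\in G_i\}$. Then
\[ \lk_{X_n}(v)=\sigma_I*\Theta, \]
where $\sigma_I$ is a simplex with one vertex $w_i$ for each $i\in I$, and $\lk_{G_i}(v)$ is obtained by deleting $w_i$. The complex $\Theta$ is a flag sphere if $v$ is not on the tube, and is the cone on a flag sphere if it is.

The point $x$ lies in the interior of a simplex $\rho$ of $\tau$ whose colors are those not in $I$. The copies of $X_n$ containing $x$ correspond to the maximal simplices of $\lk_\tau(\rho)$, each of which has one vertex of each color in $I$. If two of these share exactly their vertices with colors in $J\subset I$, then the corresponding copies of $X_n$ are glued along $\bigcap_{i\in I\sss J}G_i$. So the corresponding copies of $\sigma_I$ are glued along the face spanned by the $w_j$, $j\in J$. It follows that
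\[ \lk_E(x)=\lk_\tau(\rho)*\Theta. \]
Since $\tau$ is a flag PL triangulation of a closed manifold, $\lk_\tau(\rho)$ is a flag PL sphere. This proves the claim about $E$. The same argument, applied to $\Sigma$ in place of $X_n$, proves the claim about $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main specific}]
By Lemma~\ref{lem:E tile} and \eqref{eq:decomposition}, $K$ and $L$ are nonempty links in $M$. The exterior of $\{0,z_0\}$ in $D^2$ is a pair of pants, which we identify with the tile $U$ from \S\ref{sub:connector}. Then
\[ E_L=E\cup(K\times U), \]
glued along $K\times C$. By Lemma~\ref{lem:tiles}, this is a tile whose only side is the product of $K$ with the two inner circles of $U$. Since $L$ consists of two copies of the tile $K$, this proves (1).

For (2), let $k\geq2$. Take a graph consisting of two vertices, the \emph{poles}, joined by $k$ arcs $\beta_j$, $j\in\mathbb Z/k$, each with two edges. Identify $\beta_0\cup\beta_1$ with $C$, and attach a cylinder $C\times[0,1]$ along $C\times\{0\}$ to each circle $\beta_j\cup\beta_{j+1}$, equivariantly with respect to the rotation $\beta_j\mapsto\beta_{j+1}$. The result $S_k$ is a sphere with $k$ holes. Each pole lies in $2k\geq4$ squares, every other interior vertex lies in four, and boundary vertices lie in two. So $S_k$ is a tile.

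The group $\mathbb Z/k$ acts on $S_k$ by cubical automorphisms. It fixes the poles, acts freely elsewhere, and permutes the boundary circles simply transitively. The quotient is a cylinder with one end folded shut, that is, a disk. We identify it with $D^2$, by the identity on $C$, so that the poles map to $0$ and $z_0$.

Now attach a copy of $E$ along $K\times C$ to each of the $k$ sides of $K\times S_k$, and call the result $M_k$. By Lemma~\ref{lem:tiles}, $M_k$ is a tile without boundary, so it is a closed, nonpositively curved PL manifold. It is connected, since $E$ is connected and $K$ is nonempty. The action of $\mathbb Z/k$ on $S_k$ extends to an isometric action on $M_k$ permuting the copies of $E$. By \eqref{eq:decomposition}, the quotient is $M$, and $M_k\to M$ is a cyclic cover branched over $K\times\{0,z_0\}=L$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quotient}]
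A cyclic cover branched over a smooth link is a smooth manifold on which the deck group acts smoothly, so $M_2$ proves the first statement. By Stone's theorem, a simply connected PL $n$--manifold with a piecewise Euclidean $\CAT(0)$ metric is homeomorphic to $\mathbb R^n$; see \cite{Stone} and \cite[\S3b]{DJ}. This applies to the universal cover of $M_2$. The group of all lifts of the two deck transformations of $M_2\to M$ then proves the second statement.
\end{proof}

\section{Filling links}\label{sec:filling}

We follow the strategy of \cite{LW1,LW2}. That is, we find an action on a uniformly hyperbolic space in which every element that survives in $\pi_1M$ has large displacement, and then apply Theorem~\ref{thm:KW}. The universal cover $\widetilde E$ of $E=E(\tau)$ need not be hyperbolic, so we use a graph of hyperplanes instead.

\subsection{Constructing an appropriate action}
Pass to the cubical subdivisions of $X_n$ and $E$, rescaled so that edges have unit length. Each side $G_i$ of $X_n$ then has an embedded open collar $G_i\times[0,1)$, and $G_i\times\{\frac12\}$ is a disjoint union of hyperplanes. A \emph{wall} is a component of the preimage in $\widetilde E$ of one of the sets $G_i\times\{\frac12\}$, and a \emph{region} is a component of the complement of all the walls. The set $\W$ of walls is a $\pi_1E$--invariant set of hyperplanes of the $\CAT(0)$ cube complex $\widetilde E$. Hence $\pi_1E$ acts isometrically on $\mathcal G(\W)$.

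\begin{lemma}\label{lem:stars}
The image in $M$ of any wall or region is contained in the star of a vertex of $\tau$.
\end{lemma}

\begin{proof}
The complement of $\pi^{-1}(\bar G_i)$ in $M$ is the disjoint union of the open stars of the vertices of color $i$. Walls and regions are connected, so it suffices to show that the image of each in $X_n$ misses some $G_i$. For a wall this is clear.

For each $i$, the image of a region is either contained in the half collar $G_i\times[0,\frac12)$, or is disjoint from it. Suppose that some point lies in all $n+1$ half collars. In the smallest cube containing this point, a vertex nearest to it then lies in every $G_i$. This is impossible, because the facets of $\Delta^n$ have empty intersection.
\end{proof}

\begin{proposition}\label{prop:action}
Let $R$ be a positive integer. If the simplices of $\tau$ have sufficiently small diameter, then every $g\in\pi_1E$ that moves a point of $\mathcal G(\W)$ a distance at most $R$ has trivial image in $\pi_1M$.
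\end{proposition}

\begin{proof}
Choose $\epsilon>0$ so that every subset of $M$ of diameter at most $\epsilon$ lies in a ball. Assume that every vertex star of $\tau$ has diameter at most $\epsilon/(2R+3)$.

Suppose two walls are adjacent in $\mathcal G(\W)$. A shortest edge path between their carriers crosses only hyperplanes that separate the carriers, so it crosses no wall. Hence there is a region whose closure meets both walls.

If $g$ moves a point at most $R$, then it moves some vertex $W\in\W$ at most $R+1$. Pick a point $x$ on the wall $W$. By the previous paragraph, $x$ can be joined to $gx$ by a concatenation of at most $2R+3$ paths, each contained in a wall or in the closure of a region. This path projects to a loop representing the conjugacy class of $g$. By Lemma~\ref{lem:stars}, the loop has diameter at most $\epsilon$ in $M$, and so is null-homotopic there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:filling specific}]
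Let $R$ be an integer greater than $\delta_0\,c(j)$ for all $j\leq m$, where $\delta_0$ and $c(j)$ are from Theorems~\ref{thm:hagen} and \ref{thm:KW}. Note that $R$ does not depend on $\tau$. Take $\tau$ as in Proposition~\ref{prop:action}.

Let $f\colon\Gamma\to M\sss L$ be a map of a finite connected graph, such that $\pi_1\Gamma$ and its image in $\pi_1M$ both have rank $j$, with $1\leq j\leq m$. Since $K\subset L$ and $M\sss K$ deformation retracts to $E$, there is a homomorphism
\[ \varphi\colon\pi_1\Gamma\xrightarrow{\ f_*\ }\pi_1(M\sss L)\longrightarrow\pi_1E \]
compatible with the maps to $\pi_1M$. Let $g_1,\ldots,g_j$ be the images under $\varphi$ of a basis, and apply Theorem~\ref{thm:KW} to their action on $\mathcal G(\W)$.

Suppose $(g_1,\ldots,g_j)$ is Nielsen equivalent to a tuple whose first entry moves some point less than $\delta_0\,c(j)$. By Proposition~\ref{prop:action}, this entry is trivial in $\pi_1M$. The image of $\pi_1\Gamma$ in $\pi_1M$ is then generated by $j-1$ elements, a contradiction. Therefore $g_1,\ldots,g_j$ freely generate a free group. So $\varphi$ is injective, and hence so is $f_*$.
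\end{proof}

\end{document}
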